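\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{remx}[teo]{Remark}
\newenvironment{rem}{\begin{remx}\rm}{\end{remx}}
\newenvironment{beweis}{\noindent{\em Proof:}}{\hfill$\rule{2mm}{2mm}$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\gt}{\mathbin{\hat\otimes}}
\newcommand{\tw}{^{\mathrm{tw}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ph}{\psi^{1/2}}
\newcommand{\sS}{\mathsf S}
\newcommand{\sF}{\mathsf F}
\newcommand{\sW}{\mathsf W}
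\newcommand{\sP}{\mathsf P}
\newcommand{\sw}{\mathsf w}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}

\title{\bf Quantization of the chiral central charge\\ of invertible lattice states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an invertible state of a two-dimensional lattice system has a
chiral central charge $c$, an additive invariant of its phase, which satisfies
$c\in8\Z$ for spin systems and $c\in\frac12\Z$ for the CAR-Algebra. We assume
no symmetry, no smallness of the interaction and no effective field theory.
The number $c$ is read off from the modular group of a half-plane algebra.
Its quantization follows by continuing this group analytically and comparing
the result with an obstruction attached to the permutations of three copies
of the state.

On Fock states $2c$ is the Chern number. Hence the $p+ip$ superconductor
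generates a direct summand $\Z$ of the group of invertible fermionic phases.
\end{abstract}

AMS-class: 46L10, 46L40, 81T05, 82B10

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A pure state of a quantum lattice system in the plane is called invertible if,
after a second state has been stacked on it, it can be turned into a product
state by local operations. Field theory predicts that such a state has a
chiral central charge $c$ and that
\begin{equation}\label{Quant}
 c\in8\Z\quad\mbox{for spin systems},\qquad
 c\in\tfrac12\Z\quad\mbox{for fermionic systems}
\end{equation}
(see \cite{Kitaev,FH}). The prediction presupposes a conformal field theory on
the edge or a relativistic field theory in the bulk. Our purpose is to derive
(\ref{Quant}) from the lattice state alone. With the definitions of
Subsection~\ref{Nets}, the result is the following.

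\begin{teo}\label{Main}
There is a real function $c$ on two-dimensional invertible states, constant on
phases and additive under stacking, such that:
\begin{itemize}
\item[(i)] $c\in8\Z$ for every invertible state of a spin system.
\item[(ii)] $c\in\frac12\Z$ for every invertible state of a fermionic system.
\item[(iii)] $c=\nu(P)/2$ for every invertible Fock state whose basis
projection $P$ satisfies the decay condition (\ref{HS}). Here $\nu(P)$ is the
Chern number (\ref{Index}).
\end{itemize}
\end{teo}

The ground state of the $p+ip$ superconductor is an invertible Fock state with
$\nu=\pm1$ (cf.~\cite{Kitaev,Sop1}). So $2c$ maps the group of invertible
fermionic phases onto $\Z$, and this group is $\Z\oplus\ker c$.

Kitaev proposed a microscopic definition of $c$ which rests on assumptions
about thermal states \cite[Appendix~D]{Kitaev}. The modular commutator of Kim,
Shi, Kato and Albert \cite{KSKA} uses only the ground state, but it is not an
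invariant of the phase in general \cite{GL} (see \cite{Yang} for the role of
approximate Markov assumptions). The work closest to ours is due to Sopenko.
In \cite{Sop1} he obtains an invariant of finite order from the permutations
of several copies of an invertible state, and shows that it detects $\nu$
modulo $48$. In \cite{Sop2} he refines it for spin systems, by means of
reflection positivity, to a sequence of phase factors which conjecturally
determines $c$. The existence of an integer invariant corresponding to
$c\in8\Z$ is recorded there as an open conjecture. Jones, Sopenko and
Thorngren \cite{JST} relate invertible phases to holomorphic conformal nets
and announce that a nonzero central charge implies nontriviality.

We define $c$ as follows. Let $M$ be the von Neumann algebra of a half-plane.
After stabilization, $M$ has a weight $\psi$ whose modular group is a product
$\alpha_t\beta_t$ of two flows, one for each boundary ray. The product
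preserves $\psi$, but its factors need not:
\[
 \psi\circ\beta_t=e^{\kappa t}\,\psi\,,\qquad \kappa=\frac{\pi c}{12}\,.
\]
Nothing in this formula suggests that $\kappa$ is discrete. The main step of
the paper is the identity
\begin{equation}\label{Key}
 \mu=\pm\,e^{-i\kappa/2}\,,
\end{equation}
where $\mu$ is a scalar built from automorphisms which permute three copies of
$M$ near one ray only. Finite group cohomology gives $\mu^6=1$, hence
$c\in8\Z$. Sixteen copies of a fermionic system can be freed of their grading,
which gives $16c\in8\Z$.

Several ideas are borrowed. The use of permutation defects and of reflection
positivity comes from \cite{Sop1,Sop2}. That the response of a chiral theory
to modular flow obstructs a local tensor factorization was argued on physical
grounds in \cite{HOW}. The way in which the scaling constant of a weight turns
into a phase has a model in the Radon--Nikodym theorem of Vaes \cite{Vaes}.
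For the self-dual CAR-Algebra, its twist operator and its twisted duality we
rely on \cite{Araki,BJL}.

Section~\ref{Basic} introduces graded nets and derives the locality properties
of invertible ones. In Section~\ref{Split} we split the modular group and
define $c$. Section~\ref{Flip} analyzes the automorphism which exchanges the
right ends of two copies of $M$. The identity (\ref{Key}) and part~(i) are
proved in Section~\ref{Spin}, and part~(ii) in Section~\ref{Fermi}.
Section~\ref{Chern} relates $c$ to the Chern number, using a computation for
the chiral Majorana field which is given in the appendix.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic structure of graded nets}\label{Basic}

Our reference for weights, standard forms and Connes cocycles is \cite{Tak}.
Hilbert spaces are separable, and weights are normal, semifinite and faithful.
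A {\em flow} is a continuous one-parameter group of automorphisms.

\subsection{Graded tensor products}

Hilbert spaces are graded by a self-adjoint unitary $Z$. Unless stated
otherwise, algebras, states and weights are invariant under $\gamma:=\Ad Z$,
and automorphisms commute with $\gamma$. With the twist
$\widetilde Z=(1+iZ)/(1+i)$ put $Q\tw:=\widetilde Z\,Q'\,\widetilde Z^*$.
This is the algebra of all operators which commute with $Q$ in the graded
sense. The intersection $Q\cap Q\tw$ is the even part of the centre, and we
call $Q$ a {\em graded factor} if it is trivial. We call $Q$ {\em ample} if
its even part is properly infinite and it contains an odd unitary. In the
{\em ungraded case}, where $Z=1$ on all spaces, the odd unitary is not required.

The graded tensor product $\gt$ is formed as in \cite[Section~2.1]{BJL}.
Modular groups and Connes cocycles of product weights are the products of those
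of the factors. A faithful normal state of $Q_2$ gives a normal conditional
expectation $Q_1\gt Q_2\to Q_1$, which we call a {\em slice map}. An
automorphism is {\em inner} if it is $\Ad v$ for an even unitary $v$. It is
{\em graded inner} if it is $\Ad v\circ\gamma^{|v|}$ for a unitary $v$ of
degree $|v|\in\{0,1\}$.

\begin{lem}\label{Graded}
\begin{itemize}
\item[(i)] If $Q_i\subset M_i$, then
$(Q_1\gt Q_2)\tw\cap(M_1\gt M_2)=(Q_1\tw\cap M_1)\gt(Q_2\tw\cap M_2)$.
\item[(ii)] Let $\theta_1,\theta_2$ be automorphisms of graded factors. If
$\theta_1\gt\theta_2$ is inner, then $\theta_1$ is graded inner. If $\theta_1$
is graded inner, then $\theta_1\gt\theta_1$ is inner.
\item[(iii)] Let $\sigma,\tau$ be flows of a graded factor with
$\tau_t\sigma_{-t}$ inner for all $t$. Then $\tau_t=\Ad u_t\circ\sigma_t$ for a
continuous even $\sigma$-cocycle $u$. If $\sigma$ is the modular group of a
weight, so is $\tau$.
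\item[(iv)] Two faithful normal graded representations $\pi_1,\pi_2$ of $Q$ with
$\pi_i(Q)\tw$ ample are intertwined by an even unitary.
\item[(v)] If $Q_1\gt Q_2$ is a type I factor, so is $Q_1\gt Q_1$. In the
ungraded case so is $Q_1$.
\end{itemize}
\end{lem}
\begin{beweis}
(i) As $Q\tw\cap M=(Q\vee M\tw)\tw$, we may take $M_i=\cL(\cH_i)$. If
$x\in(Q_1\gt Q_2)'$ has degree $(j,k)$ for the two gradings, then
$x(1\otimes Z_2^j)$ commutes with $Q_1\otimes Q_2$, and Tomita's commutation
theorem applies.

(ii) Let $u$ implement $\theta_1\gt\theta_2$. For some homogeneous $b$ in the
second algebra the slice $v$ of $ub$ is nonzero. It satisfies
$v\gamma^{|v|}(a)=\theta_1(a)v$, so $v^*v$ and $vv^*$ are scalars. For the
second assertion use $v\gt v$.

(iii) The pairs $(u,t)$ with $u$ even and $\tau_t=\Ad u\circ\sigma_t$ form a
Polish central extension of $\R$ by $\T$, and such an extension splits. The
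last claim is Connes' converse of the cocycle theorem.

(iv) Ampleness gives $(\pi_i,Z)\cong(\pi_i,Z)\oplus(\pi_i,-Z)$. This is
$\pi_i\oplus\pi_i\gamma$ graded by the exchange of the summands. Without
gradings $\pi_1\cong\pi_2$, since both commutants are properly infinite.

(v) $Q_1$ is a graded factor. Its even part is the range of a faithful normal
expectation on a type I factor, so it has a minimal projection $e$. Then
$eQ_1e$ is $\C$ or the Clifford algebra with one generator. Thus the corner of
$Q_1\gt Q_1$ given by $e\gt e$ is $\C$ or $M_2(\C)$. The central support of
$e\gt e$ is even, hence equal to $1$.
\end{beweis}

\subsection{Nets and lattice states}\label{Nets}

Arcs of $S^1$ are half-open, and $X,Y,D$ denote finite unions of arcs.

\begin{defi}
A net is a family of von Neumann algebras $\cM(X)\subset\cL(\cH)$ with
\[
 \cM(X\cup Y)=\cM(X)\vee\cM(Y)\,,\qquad
 \cM(S^1\setminus X)\subset\cM(X)\tw\,,\qquad \cM(S^1)=\cL(\cH)\,.
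\]
A factorization of mesh $\delta$ is a finite family of type I factors $F_i$
generating $\cL(\cH)$, such that $F_i\subset F_j\tw$ for $i\ne j$ and
$F_i\subset\cM(X_i)$ for arcs $X_i$ shorter than $\delta$. The net is trivial
if it has factorizations of every mesh. It is invertible if
$\cM\gt\check\cM$ is trivial for some net $\check\cM$.
\end{defi}

Every $\cM(X)$ is a graded factor. An operator which commutes in the graded
sense with some of the $F_i$ lies in the algebra generated by the others. We
write $\cM^k$ for the $k$-th tensor power, and call a net ample if the algebras
of all nonempty arcs are ample.

A {\em lattice system} is a locally finite family of sites in $\R^2$. In a
fermionic system each site carries an algebra CAR$(\mathfrak h_x,\Gamma_x)$
with $\dim\mathfrak h_x$ finite and even. In a spin system it carries an
ungraded matrix algebra. Let $\mathfrak A(X)$ be the C*-algebra of the sites
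whose direction lies in $X$ (a site at the origin is given any direction). An
even pure state $\omega$ defines the net
$\cM_\omega(X):=\pi_\omega(\mathfrak A(X))''$. An automorphism has
{\em spread} $\delta$ if it and its inverse map each $\mathfrak A(X)$ into the
algebra of the $\delta$-neighbourhood of $X$.

Two states $\omega_1,\omega_2$ are {\em in the same phase} if for every
$\delta>0$ there are pure product states $\phi_1,\phi_2$ and an automorphism
$\theta$ of spread $\delta$ such that $\omega_1\gt\phi_1$ is unitarily
equivalent to $(\omega_2\gt\phi_2)\circ\theta$. A state $\omega$ is
{\em invertible} if some $\omega\gt\check\omega$ is in the phase of the product
states. For spin systems all auxiliary systems are spin systems as well. This
relation is implied by the one in \cite[Section~2.4]{Sop1}. The latter holds
for states connected by the spectral flow of a gapped path of local
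Hamiltonians (see \cite[Section~3]{NO} and \cite{Sop1}). So
Theorem~\ref{Main} also applies to these notions of phase.

A pure product state on any countable family of sites has a trivial net $\cT$,
which is ample if every arc contains infinitely many sites. If $\omega$ is
invertible, collect in $\cT$ the product states needed for
$\delta=1,\frac12,\frac13,\ldots$ Then
\begin{equation}\label{LatInv}
 \cM_\omega\gt\cM_{\check\omega}\gt\cT\quad\mbox{is trivial.}
\end{equation}
Thus $\cM_\omega$ is invertible, and from now on we work with nets.

\subsection{Cuts and locality}

Let $I$ be the upper half circle, parametrized counterclockwise by $[0,1)$.
(The arguments of this subsection apply to any proper arc.) Put $M:=\cM(I)$ and
\[
 M_D:=\cM(D)\tw\cap M\,,\qquad D\subset I\,.
\]
Since $M_D\supset\cM(I\setminus D)$, it is a graded factor. We use the same
notation for nets $\check\cM$ and $\cN$. An arc $C\subset I$ is {\em interior}
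if its closure avoids the endpoints of $I$. We then write $I=L\cup C\cup R$
with $L$ to the left and $R$ to the right of $C$. For an arc $X$, we denote by
$X^+$ an arc which is a neighbourhood in $I$ of its closure. An automorphism
of $M$ is {\em supported in} $X$ if it fixes $\cM(I\setminus X)$ pointwise.

\begin{lem}\label{Cut}
Let $\cN$ be trivial and let $C$ and $C^+$ be interior. There are
decompositions $N=N_L\gt N_R$ and $\cN(C)=C_L\gt C_R$ with
\[
 N_L=\cN(L)\vee C_L\,,\qquad N_R=C_R\vee\cN(R)\,,
\]
and type I factors $G_L,G_R\subset\cN(C^+)$ with $C_L\subset G_L\subset N_L$
and $C_R\subset G_R\subset N_R$. We call this a cut in $C$.
\end{lem}
\begin{beweis}
Take a factorization of small mesh $\delta$. The midpoints of $C$ and of
$S^1\setminus I$ divide the circle into two arcs. Sorting the $F_i$ by the
midpoints of the $X_i$ gives $\cL(\cH)=F_L\gt F_R$. The algebra of the
$\delta$-neighbourhood of the midpoint of $C$ lies in the algebra generated by
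those $F_i$ which are contained in $\cN(C)$. The algebras of the two remaining
pieces of $I$ lie in $F_L$ and $F_R$. So we may take $C_L:=\cN(C)\cap F_L$,
and for $G_L$ the algebra generated by the $F_i\subset F_L$ with
$X_i\cap C\ne\emptyset$. Do the same on the right.
\end{beweis}

\begin{lem}\label{Local}
Let $\cM$ be ample and let $\cN=\cM\gt\check\cM$ be trivial. Let $X\subset I$
be an arc and $C$ an interior arc.
\begin{itemize}
\item[(i)] $M_{I\setminus X}\subset\cM(X^+)$. Automorphisms supported in arcs
with disjoint closures commute.
\item[(ii)] There is a type I factor $F$ with $\cM(C)\subset F\subset\cM(C^+)$.
\item[(iii)] Let $D\supset C$, $A:=M_{D\cup R}$ and $B:=M_{D\cup L}$. Then
$M_D=A\gt B$. For a cut in $C$ we have $A\gt\check A=N_D\cap N_L$ and
$B\gt\check B=N_D\cap N_R$.
\item[(iv)] An automorphism supported in $C$ is graded inner, with implementing
unitary in $M_{I\setminus C}$.
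\end{itemize}
\end{lem}
\begin{beweis}
(i) Let $X=[0,b)$ and take a cut in $X^+\setminus X$. An element of
$M_{I\setminus X}$ commutes in the graded sense with $N_R$, so it lies in
$N_L\subset\cN(X^+)$. Now apply a slice map. The case $X=[a,1)$ is symmetric,
and for interior $X$ we use the two cases one after the other. Consequently an
automorphism supported in $X$ maps $\cM(X)$ into $\cM(X^+)$. The second claim
is now checked on the algebras of the two arcs and of their complement.

(ii) Let $Y$ be the complement of an arc slightly larger than $C$. For small
mesh, $\cM(C)$ and $\cM(Y)$ lie in algebras generated by disjoint sets of the
$F_i$, so they generate $\cM(C)\gt\cM(Y)$. By Lemma~\ref{Graded}~(iv) the
representations of this algebra on $\cH$ and $\cH\gt\cH$ are equivalent. This
gives $\cM(C)\subset F\subset\cM(Y)\tw$. The last algebra commutes in the
graded sense with all $F_i$ such that $X_i\subset Y$. So it lies in
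$\cN(C^+)$, and by slicing in $\cM(C^+)$.

(iii) We have $\cN(D)=D_L\gt D_R$ and $\cN(D\cup R)=D_L\gt N_R$, where
$D_L:=\cN(D\cap L)\vee C_L$ and $D_R$ is defined likewise.
Lemma~\ref{Graded}~(i) gives the last two equations and
$M_D\gt\check M_D=(A\gt\check A)\gt(B\gt\check B)$. Slicing yields the first.

(iv) Choose a type I factor $F$ with $\cM(C^+)\subset F\subset M$. By (iii)
and (i), $F\tw\cap M\subset M_{C^+}\subset\cM(I\setminus C)$. So the
automorphism fixes $F\tw\cap M$ pointwise and restricts to $F$, where it is
implemented by a homogeneous unitary. The claim follows.
\end{beweis}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Splitting the modular group}\label{Split}

For a trivial net, a cut decomposes the grading, the flip and the modular
group into a left and a right part. We now transfer these decompositions to an
invertible net. Up to Proposition~\ref{Exist}, the nets $\cM,\check\cM$ are
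ample, $\cN=\cM\gt\check\cM$ is trivial, and we use a cut in $C$.

\begin{lem}\label{Descent}
Let $D,A,B$ be as in Lemma~\ref{Local}~(iii), with $L\not\subset D$ and
$R\not\subset D$. Let $\theta,\check\theta$ be automorphisms of
$M_D,\check M_D$ with $\theta\gt\check\theta=\Ad w\circ\vartheta$, where
$w\in N_D$ is even and $\vartheta$ preserves $A\gt\check A$ and
$B\gt\check B$. Then some inner perturbation of $\theta\gt\theta$ preserves
$A\gt A$ and $B\gt B$. In the ungraded case some inner perturbation of
$\theta$ preserves $A$ and $B$.
\end{lem}
\begin{beweis}
Represent $A$ and $B$ faithfully on $K_A$ and $K_B$, and form $A\tw,B\tw$ on
these spaces. On $K_A\gt K_B$ put $Q:=\theta(A)\vee A\tw$, and define
$\check Q$ likewise. Then $Q\gt\check Q=w\,\cL(K_A\gt K_{\check A})\,w^*$.
After doubling, if necessary, $Q$ is a type I factor by
Lemma~\ref{Graded}~(v). Write $K_A\gt K_B=K_1\gt K_2$ with $Q=\cL(K_1)$. Then
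$\theta(B)\vee B\tw\subset\cL(K_2)$. As $A$ and $B$ are ample, there are even
unitaries $K_1\to K_A$ and $K_2\to K_B$ intertwining $A\tw$ and $B\tw$
respectively. Their product $u$ lies in $A\gt B$, and $\Ad u\circ\theta$ maps
$A$ into $A$ and $B$ into $B$. Both maps are onto, because the images generate
$A\gt B$.
\end{beweis}

\begin{lem}\label{Pieces}
Let $\theta\in\mathrm{Aut}\,M$ fix $\cM(C)$ pointwise and map $\cM(L)$ into
$N_L$ and $\cM(R)$ into $N_R$. Then $\theta=\theta_L\theta_R$ with
$\theta_L,\theta_R$ supported in $L,R$. The maps
$\theta\mapsto\theta_L,\theta_R$ are continuous homomorphisms.
\end{lem}
\begin{beweis}
The automorphism $\theta\gt\id$ maps $N_L$ and $N_R$ into themselves, hence
onto themselves. Extend its restriction to $N_L$ by the identity of $N_R$. The
result fixes $\check\cM(L)$ and $\cN(C\cup R)$ pointwise. So it fixes
$\check M$ and restricts to an automorphism $\theta_L$ of $M$. Define
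$\theta_R$ in the same way.
\end{beweis}

Let $\Theta$ be either the grading $\gamma$ of a net or the graded flip
$\Sigma$ of the tensor product of a net with itself. A {\em right half} of
$\Theta$ with transition in an interior arc $T$ is an automorphism of the
algebra of $I$ which is the identity to the left of $T$ and equals $\Theta$ to
the right of $T$.

\begin{pro}\label{Halves}
The grading of $\cM^2$ and the flip of $\cM^2\gt\cM^2$ have right halves with
transition in any interior arc. In the ungraded case so has the flip of
$\cM\otimes\cM$.
\end{pro}
\begin{beweis}
Consider first $\Theta=\gamma$. Write $T=C^+$ and $D:=C\cup(I\setminus T)$,
and take $F$ from Lemma~\ref{Local}~(ii). On $F$, $\Theta$ is implemented by an
even unitary $z\in F$. Put $\theta:=\Ad z^*\circ\Theta$. It is trivial on
$\cM(C)$ and equals $\Theta$ outside $T$. Construct $\check\theta$ in the same
way, and $\vartheta$ from $\Theta\gt\check\Theta$ and $G_L\vee G_R$. Then
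$\vartheta$ preserves $N_L$ and $N_R$. It agrees with $\theta\gt\check\theta$
on $\cN(D)$ and differs from it by an inner automorphism. Lemma~\ref{Descent}
gives an even unitary $u\in M_D\gt M_D$ such that Lemma~\ref{Pieces} applies to
$\Ad u\circ(\theta\gt\theta)$. The right factor is the required half. For
$\Theta=\Sigma$ repeat the argument with $\cM\gt\cM$, $F\gt F$ and the doubled
cut.
\end{beweis}

\begin{defi}
A weight $\psi$ on $M$ is split if $\sigma^\psi_t=\alpha_t\beta_t$ for
commuting flows $\alpha,\beta$ supported in $[0,\frac13)$ and $[\frac23,1)$
respectively.
\end{defi}

The weights $\psi\circ\beta_t$ and $\psi$ have the same modular group, so their
Connes cocycle is even and central, hence scalar. By lower semicontinuity of
$\psi$ the factor is measurable in $t$. So there is a real number
$\kappa=\kappa(\psi)$ with
\begin{equation}\label{Kappa}
 \psi\circ\beta_t=e^{\kappa t}\psi\,,\qquad
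 \psi\circ\alpha_t=e^{-\kappa t}\psi\,.
\end{equation}
Tensor products of split weights are split, and $\kappa$ is additive.

\begin{pro}\label{Exist}
The net $\cM^4$ has split weights with $\alpha,\beta$ supported arbitrarily
close to the endpoints of $I$. In the ungraded case so has $\cM$.
\end{pro}
\begin{beweis}
Let $D=C$ be any interior arc. Using the trace on a type I factor which
contains $\cM(C)$, choose a weight on $M$ whose modular group $\sigma$ fixes
$\cM(C)$ pointwise. Do the same for $\check M$. On $N=N_L\gt N_R$ choose a
product weight built from the traces of $G_L$ and $G_R$. By Connes' cocycle
theorem, Lemma~\ref{Descent} applies to each $\sigma_t$.

Pass to $\cM^2$, keeping the notation. Consider the pairs $(u,t)$, with
$u\in M_D$ an even unitary, such that $\Ad u\circ\sigma_t$ preserves $A$ and
$B$. They form a Polish group which maps onto $\R$. A Borel section gives
automorphisms $a_t\gt b_t$ of $A\gt B$. After one more doubling,
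Lemma~\ref{Graded}~(ii) gives $a_ra_t=\Ad v_{r,t}\circ a_{r+t}$ with a Borel
family of even unitaries in $A$. The Borel cohomology $H^3(\R,\T)$ vanishes
(cf.~\cite{AM}), so we can choose the phases such that
$a_r(v_{t,q})v_{r,t+q}=v_{r,t}v_{r+t,q}$.

We now use the stabilization trick of \cite{Suth,PR}. The even unitaries
$(w_t\xi)(q):=v_{t,q-t}^*\,\xi(q-t)$ of $A\otimes\cL(L^2(\R))$ satisfy
$w_r\,(a_r\otimes\id)(w_t)\,v_{r,t}=w_{r+t}$. So
$\Ad w_t\circ(a_t\otimes\id)$ is a Borel one-parameter group, hence a flow.
Identify $A\otimes\cL(L^2(\R))$ with $A$ by means of even isometries $v_j\in A$
with $\sum v_jv_j^*=1$. This turns $a_t\otimes\id$ into an inner perturbation
of $a_t$. So we may assume that $a$, and likewise $b$, is a flow.

By Lemma~\ref{Graded}~(iii), $a_t\gt b_t=\Ad u_t\circ\sigma_t$ on $M_D$ for a
cocycle $u_t\in M_D$. On $M$ the right side is the modular group of a weight,
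and Lemma~\ref{Pieces} splits it.
\end{beweis}

\begin{pro}\label{Vanish}
Every split weight of a trivial net has $\kappa=0$.
\end{pro}
\begin{beweis}
Take a cut in the middle third of $I$. Then $\alpha$ fixes $N_R$ and $\beta$
fixes $N_L$ pointwise, so $\sigma^\psi=\alpha|_{N_L}\gt\beta|_{N_R}$. Compare
this with the modular group of a product state. After doubling,
Lemma~\ref{Graded}~(ii) and (iii) show that $\alpha|_{N_L}$ and $\beta|_{N_R}$
are the modular groups of weights $\psi_L$ and $\psi_R$. Then $\psi$ is a
multiple of $\psi_L\gt\psi_R$, which is $\beta$-invariant.
\end{beweis}

\begin{teo}\label{Defc}
Let $\cM$ be any invertible net. For a split weight $\psi$ of $(\cM\gt\cT)^k$,
where $\cT$ is trivial and $k\ge1$, put
\[
 c(\cM):=\frac{12\,\kappa(\psi)}{\pi k}\,.
\]
This number is independent of $\cT$, $k$ and $\psi$. It is additive and
vanishes on trivial nets. For invertible states, $c(\omega):=c(\cM_\omega)$
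depends only on the phase.
\end{teo}
\begin{beweis}
Such weights exist by Proposition~\ref{Exist}, with $\cT$ ample. Fix one,
$\check\psi$, for the inverse net, with exponent $\check k$. The product of
$\check k$ copies of $\psi$ and $k$ copies of $\check\psi$ is a split weight of
a trivial net. Hence $\kappa(\psi)/k=-\kappa(\check\psi)/\check k$. This shows
that $c$ is well defined, and additivity follows. Finally, (\ref{LatInv}) gives
$c(\omega)=-c(\check\omega)$, and states in the same phase have the same
inverses.
\end{beweis}

\begin{rem}
Proposition~\ref{Vanish} uses only one factorization of small mesh. The net
$(\cM\circ g)\gt\check\cM$ has one if $g$ is a homeomorphism of $S^1$ close to
the identity. By iteration, $c(\cM\circ g)=c(\cM)$ for all orientation
preserving $g$. So any cone may replace the half-plane.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
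\section{The half flip and the algebra $\cE$}\label{Flip}

In this section and the next there are no gradings. We first isolate the
structure which forces $\kappa$ to be discrete.

\begin{defi}\label{System}
A flip system consists of a factor $M$, a weight $\psi$, commuting flows
$\alpha,\beta$ with $\sigma_t^\psi=\alpha_t\beta_t$, and an automorphism $s$ of
$M\otimes M$ such that:
\begin{itemize}
\item[(a)] $s\,(\alpha_r\otimes\alpha_t)=(\alpha_r\otimes\alpha_t)\,s$ and
$s\,(\beta_r\otimes\beta_t)=(\beta_t\otimes\beta_r)\,s$.
\item[(b)] $s^2$ and $\Sigma s\Sigma s^{-1}$ are implemented by unitaries of
$M\otimes M$ fixed by all $\alpha_r\otimes\alpha_t$ and $\beta_r\otimes\beta_t$.
\end{itemize}
It is invertible if there are a second flip system and a decomposition
$M\otimes\check M=N_L\otimes N_R$ such that:
\begin{itemize}
\item[(c)] $\alpha_t\otimes\check\alpha_t$ fixes $N_R$ and
$\beta_t\otimes\check\beta_t$ fixes $N_L$ pointwise.
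\item[(d)] Up to an inner automorphism, $s\otimes\check s$ is the exchange
$\Sigma_R$ of the two copies of $N_R$.
\end{itemize}
\end{defi}

We fix an invertible flip system and define $\kappa$ by (\ref{Kappa}). Let
$H=L^2(M)$ be the standard bimodule. We write $m\ph$ for the GNS vector of
$m\in\mathfrak n_\psi$, and $\ph m:=J(m^*\ph)$ for $m\in\mathfrak n_\psi^*$.
Copies of $M$ and $H$ are numbered $0,1,2$, and $J$ denotes the modular
conjugation of any tensor power. On $\cK:=H\otimes H$ consider the actions
\[
 \lambda(X)\xi:=X\xi\,,\qquad \rho(X)\xi:=\xi\,s(X)\,,\qquad X\in M\otimes M\,,
\]
and their restrictions $\lambda_i,\rho_i$ to the copy $i$ of $M$. Put
\[
 \cE:=\lambda_1(M)\vee\rho_1(M)\,.
\]

\begin{lem}\label{Standard}
$\cE$ is a factor. The space $\cK$ can be identified with $L^2(\cE)$ in such a
way that the modular conjugation $\hat J$ satisfies
$\hat J\lambda(X)\hat J=\rho(\Sigma X^*)$.
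\end{lem}
\begin{beweis}
Put $K_L:=L^2(N_L)$ and $K_R:=L^2(N_R)$. By (d), $\cK\otimes\check\cK$ with its
two actions is equivalent to $(K_L\otimes K_R)^{\otimes2}$ with the right action
twisted by $\Sigma_R$. In this model
\begin{equation}\label{Model}
 \cE\otimes\check\cE=\cL(K_L)\otimes N_R\otimes N_R^{\rm op}\,,
\end{equation}
where the first factor acts on one copy of $K_L$ and the other two act on
different copies of $K_R$. This is a standard representation, in which
$\lambda_1(x)$ and $\rho_1(x)$ act from the right as $\rho_0(x)$ and
$\lambda_0(x)$. Restricting the two actions to $\cE$ makes $\cK$ an
$\cE$-bimodule, a multiple of which is a multiple of $L^2(\cE)$. By
(\ref{Model}) $\cE$ is a factor. So both bimodules are irreducible, and
therefore equivalent.
\end{beweis}

\begin{lem}\label{Strict}
Without changing $\kappa$, we may assume that $s^2=\id$ and $s\Sigma=\Sigma s$.
\end{lem}
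\begin{beweis}
We may perturb $s$ by any unitary fixed by the flows. Write
$\Sigma s\Sigma=\Ad v\circ s$, and normalize $v$ such that $\Sigma(v)=v^*$. Let
$e$ be the eigenprojection of $v$ for the eigenvalue $-1$. Tensor $M$ and $N_L$
with $\cL(\ell^2)$, equipped with the trace, and extend $\alpha,\beta,s$ by the
identity. There is a unitary $y_0\in\cL(\ell^2\otimes\ell^2)$ with
$\Sigma(y_0)=-y_0$. With the principal square root, the unitary
$y:=v^{1/2}(1-e)+e\otimes y_0$ satisfies $\Sigma(y)v=y$. So $\Ad y\circ s$
commutes with $\Sigma$, and we call it $s$ again.

Let $s^2=(s\Sigma)^2=\Ad u$. Put $\theta:=s\Sigma$, with standard implementer
$U_\theta$. By Lemma~\ref{Standard}, $J\hat J$ implements $\theta$. Hence
$J\hat J=Ju_0J\,U_\theta$ for a unitary $u_0\in M\otimes M$. The equation
$\hat J^2=1$ now reads
\[
 U_\theta^2=\theta(u_0)^*\,Ju_0^*J\,.
\]
So $\theta^2=\Ad\theta(u_0)^*$. The standard implementer of this automorphism
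is $\theta(u_0)^*J\theta(u_0)^*J$, whence $\theta(u_0)=u_0$. Thus
$s\Sigma(u)=u$. Lemma~\ref{Standard} used only (d), which also holds for
$s\Sigma$ with $L$ and $R$ exchanged. The same argument therefore gives
$s(u)=u$. Now replace $s$ by $\Ad u^{-1/2}\circ s$.
\end{beweis}

Let $\sS$ and $\sF$ be the standard implementers of $s$ and $\Sigma$. They are
commuting involutions. Since $s$ is an involution commuting with
$\sigma^{\psi\otimes\psi}$, it preserves $\psi\otimes\psi$. The operators
$\hat J$ and $J\sS\sF$ have the same adjoint action. We choose the phase of the
identification $\cK=L^2(\cE)$ such that $\hat J=J\sS\sF$. Let $U_t$ be the
standard implementer of $\alpha_t$ on $H$. By (\ref{Kappa}),
\begin{equation}\label{Ut}
 U_t(m\ph)=e^{\kappa t/2}\,\alpha_t(m)\ph\,.
\end{equation}
By (a), $V_t:=1\otimes U_t$ commutes with $\lambda_0(M)\vee\rho_0(M)=\cE'$, so
$V_t\in\cE$.

\begin{pro}\label{Hatpsi}
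There is a weight $\hat\psi$ on $\cE$ with modular group
\begin{equation}\label{Hatsigma}
 \lambda_1(m)\mapsto\lambda_1(\beta_tm)\,,\qquad
 \rho_1(m)\mapsto\rho_1(\beta_{-t}m)\,.
\end{equation}
Its GNS map $\Lambda\colon\mathfrak n_{\hat\psi}\to\cK$ satisfies
\begin{equation}\label{Lambda}
 \Lambda(xV_{-t})=(U_t\otimes1)\Lambda(x)\,,\qquad
 \sF\Lambda(x)=\epsilon\,\hat J\Lambda(\hat J\sF x\sF\hat J)\,,
\end{equation}
with a fixed sign $\epsilon$.
\end{pro}
\begin{beweis}
By (a), the standard implementers of $\beta_{-t}\otimes\beta_t$ induce the flow
(\ref{Hatsigma}) on $\cE$. The same holds for $\check\cE$. By (c) and
Lemma~\ref{Graded}~(ii),(iii), the restriction of $\beta\otimes\check\beta$ to
$N_R$ is a modular group. In view of (\ref{Model}), the product of the two
flows is a modular group of $\cE\otimes\check\cE$. The same lemma now yields
$\hat\psi$.

The unitaries $V_t$ lie in the centralizer of $\hat\psi$, and
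$\hat JV_t\hat J=U_t\otimes1$. This gives the first formula. The antiunitary
$\hat J\sF$ induces the antilinear involution of $\cE$ which exchanges
$\lambda_1(m)$ and $\rho_1(m^*)$. This involution reverses the flow
(\ref{Hatsigma}), so it preserves $\hat\psi$. Its standard implementer differs
from $\hat J\sF$ by a scalar, which is real because both operators commute with
$\hat J$.
\end{beweis}

We turn to three copies. Let $s_{ij}=s_{ji}$ act on the copies $i,j$ of
$M^{\otimes3}$, and let $\pi$ be the cyclic permutation $0\to1\to2\to0$. By (d)
and Lemma~\ref{Graded}~(ii) there is a unitary $w\in M^{\otimes3}$ with
\begin{equation}\label{Braid}
 s_{01}s_{02}=\Ad w\circ s_{12}s_{01}\,.
\end{equation}
On $H^{\otimes3}=\cK\otimes H$ let $\sw$ be right multiplication by $w$, and
put $\sW:=\sS_{12}\sw$. Extend our notation by $\lambda(X)\xi:=X\xi$ and
$\rho(X)\xi:=\xi\,s_{01}(X)$ for $X\in M^{\otimes3}$. Then (\ref{Braid}) gives
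\begin{equation}\label{Wact}
 \sW\lambda(X)\sW^*=\lambda(s_{12}X)\,,\qquad
 \sW\rho(X)\sW^*=\rho(s_{02}X)\,.
\end{equation}

\begin{lem}\label{W}
$\Ad\sW$ restricts to an involution $\hat s$ of $\cE\otimes M$ which preserves
$\Psi:=\hat\psi\otimes\psi$. The phase of $w$ can be chosen such that $\sW$ is
the standard implementer of $\hat s$. Then $\sW^2=1$, $w\,s_{12}(w)=1$, and
$\sW$ commutes with $U_t\otimes1\otimes1$.
\end{lem}
\begin{beweis}
The factor $\cE\otimes M$ is generated by $\lambda(1\otimes M\otimes M)$ and
$\rho_1(M)$. On the first algebra $\Ad\sW$ acts as $s$, and $\sigma^\Psi_t$ as
$\beta_t\otimes\alpha_t\beta_t$. On the second $\Ad\sW$ is trivial. So $\hat s$
is an involution commuting with $\sigma^\Psi$, and it preserves $\Psi$.
Conjugation by $\hat J\otimes J$ exchanges $\lambda(X)$ and
$\rho(\Sigma_{01}X^*)$. By (\ref{Wact}) it commutes with $\Ad\sW$, so $\sW$ is
a scalar multiple of the standard implementer.

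With the scalar equal to $1$ we have $\sW^2=1$, which means $w\,s_{12}(w)=1$.
By (a) and (\ref{Braid}), $\alpha_t\otimes\id\otimes\id$ multiplies $w$ by a
continuous character of $t$. The equation $w\,s_{12}(w)=1$ forces this
character to be trivial.
\end{beweis}

We keep this choice of $w$. The unitary
\[
 \mu:=w\,\pi(w)\,\pi^2(w)
\]
implements the identity by (\ref{Braid}), so it is a scalar.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quantization. The case of spin systems}\label{Spin}

We compute $\mu$ in two ways. The first is algebraic.

\begin{pro}\label{Torsion}
$\mu^6=1$.
\end{pro}
\begin{beweis}
Let $G=S_3\rtimes\Z_3$, where $\Z_3$ acts by conjugation with a $3$-cycle. By
(\ref{Braid}), the $s_{ij}$ and $\pi$ define a homomorphism
$G\to\mathrm{Out}(M^{\otimes3})$. Let $o\in H^3(G,\T)$ be its
Eilenberg--MacLane obstruction (see \cite{Suth}). It vanishes on a Sylow
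$2$-subgroup, because $s_{01}^2=\id$. The Sylow $3$-subgroup is $\Z_3^2$, and
$H^3(\Z_3^2,\T)=\Z_3^3$. Since restriction to the Sylow subgroups is injective,
$3o=0$.

So the diagonal homomorphism $G\to\mathrm{Out}\,Q$, where
$Q:=(M^{\otimes3})^{\otimes3}$, comes from an extension of $G$ by the unitary
group of $Q$. In this extension choose $a$ and $p$ over the transposition $(01)$
and the generator of $\Z_3$, inducing $s_{01}^{\otimes3}$ and $\pi^{\otimes3}$.
Then $a^2$ and $p^3$ are scalars, which we normalize to $1$. Put $d:=pap^{-1}$,
$b:=pdp^{-1}$ and $\tilde w:=(ab)(da)^{-1}\in Q$. By (\ref{Braid}),
$\tilde w$ is a scalar multiple of $w^{\otimes3}$. Moreover
$\tilde w\cdot d\tilde wd=(aba)^2=1$, so Lemma~\ref{W} gives
$\tilde w=\pm w^{\otimes3}$. Finally,
\[
 \pm\mu^3=\tilde w\cdot p\tilde wp^{-1}\cdot p^2\tilde wp^{-2}
 =(ab)(da)^{-1}(da)(bd)^{-1}(bd)(ab)^{-1}=1\,.
\]
\end{beweis}

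The second computation is analytic. If $\sP$ is the standard implementer of
$\pi$, then $(\sP^*\sw)^3=\mu$. We will construct vectors in $H^{\otimes3}$,
depending on three elements of $\cE$, on which $\sP^*\sw$ acts by permuting
these elements.

Call $\xi\in\cK$ {\em bounded} if there are bounded operators
$l_\xi,r_\xi\colon H\to\cK$ with
\[
 l_\xi(\ph m^*)=\rho_0(m^*)\xi\,,\qquad r_\xi(m\ph)=\lambda_0(m)\xi\,,
 \qquad m\in\mathfrak n_\psi\,.
\]
If $\xi$, respectively $\eta$, is bounded, their Connes fusion over the copy
$0$ is the vector
\begin{equation}\label{Fusion}
 \xi\boxtimes\eta:=(l_\xi\otimes1)\,\eta\,,\qquad\mbox{respectively}\qquad
 \xi\boxtimes\eta:=\sS_{01}\,(r_\eta)_{0\to02}\,\sS\xi\,,
\end{equation}
of $H^{\otimes3}$. In the second formula $r_\eta$ maps the copy $0$ of $H$ to
the copies $0$ and $2$. The formulas agree if both vectors are bounded. Indeed,
for an orthonormal basis $e_i$ of $H$ we then have
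$\sS\xi=\sum a_i\ph\otimes e_i$ and $\eta=\sum\ph b_j\otimes e_j$, and both
give $\sS_{01}\sum a_i\ph b_j\otimes e_i\otimes e_j$. From now on $U_t$ acts on
the copy $0$. By (\ref{Ut}),
\begin{equation}\label{Scale}
 U_t\xi\boxtimes U_t\eta=e^{\kappa t/2}\,U_t(\xi\boxtimes\eta)\,.
\end{equation}

By a Gaussian average we mean an integral against $e^{-j(t-\zeta)^2}dt$ with
$j\in\mathbb N$ and $\zeta\in\C$. Let $\mathfrak a$ be the span of the Gaussian
averages, over both flows, of elements of
$\mathfrak n_\psi\cap\mathfrak n_\psi^*$. For $m\in\mathfrak a$ put
$\tilde m:=\sigma^\psi_{i/2}(m)$, so that $m\ph=\ph\tilde m$. The vectors
\[
 k(g,m,n):=(1\otimes g)\,\sS(m\ph\otimes n\ph)\,,\qquad g,m,n\in\mathfrak a\,,
\]
are total in $\cK$. They are bounded, with
\begin{equation}\label{lr}
 l_k\,\xi=(1\otimes g)\,\sS(m\xi\otimes n\ph)\,,\qquad
 r_k\,\xi=(\xi\otimes g\ph)\,s(\tilde m\otimes\tilde n)\,.
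\end{equation}

\begin{lem}\label{Regular}
There is a subspace $\mathfrak r\subset\mathfrak n_{\hat\psi}$ such that
$\Lambda(\mathfrak r)$ is dense and consists of bounded vectors, with the
following property. For $x\in\mathfrak r$ the map $t\mapsto xV_t$ extends to a
function $\C\to\mathfrak r$ for which $xV_t$, $\Lambda(xV_t)$ and
$l_{\Lambda(xV_t)}$ are entire in norm.
\end{lem}
\begin{beweis}
The dense space of bounded vectors is invariant under $\cE$. It is also
invariant under $U_t$ and under the modular unitaries $\hat\Delta^{it}$ of
$\hat\psi$. In fact these act on $\lambda_0(M)$ and $\rho_0(M)$ by $\alpha_t$
or $\beta_{\pm t}$, so they multiply $\|l_\xi\|$ and $\|r_\xi\|$ by at most
$e^{|\kappa t|/2}$. Gaussian averages over these groups therefore preserve
boundedness. In particular, the bounded vectors in the domain of
$\hat\Delta^{1/2}$ are dense.

For such a vector $\xi$, left multiplication by $\xi$ is closable and its
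closure is affiliated with $\cE$. Its polar decomposition gives projections
$e_j\in\cE$ with $e_j\xi\in\Lambda(\mathfrak n_{\hat\psi})$ and $e_j\xi\to\xi$
\cite[Section~VI.1]{Tak}. The vectors $e_j\xi$ are still bounded. So we may take
for $\mathfrak r$ the span of the Gaussian averages of $t\mapsto yV_t$, where
$y\in\mathfrak n_{\hat\psi}$ and $\Lambda(y)$ is bounded.
\end{beweis}

For $x,y,z\in\mathfrak r$ define
\[
 \pi_0(x):=\sW(\sF x\sF\otimes1)\sW\,,\qquad
 Y(x,y,z):=\pi_0(x)\big(\Lambda(y)\boxtimes\Lambda(z)\big)\,.
\]

\begin{pro}\label{Rotate}
$\;\sP^*\sw\,Y(x,y,z)=\epsilon\,e^{-i\kappa/4}\;Y(y,zV_{-i/2},x)$.
\end{pro}
\begin{beweis}
Note first that
\begin{equation}\label{Pi0}
 \sP\,\pi_0(y)\,\sP^*=\sw\,(y\otimes1)\,\sw^*\,,\qquad y\in\cE\,.
\end{equation}
Indeed, by (\ref{Braid}) and (\ref{Wact}), both sides send $\lambda_1(m)$ to
left multiplication by $m_1$, and $\rho_1(m)$ to right multiplication by
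$s_{12}s_{01}(m_1)$. Here $m_i$ denotes $m$ in the copy $i$.

Let $k:=k(g,m,n)$, $m':=\alpha_{i/2}(m)$ and $k':=k(g,m',n)$. We claim that
\begin{equation}\label{Move}
 \sw\,\pi_0(x)\big(\Lambda(y)\boxtimes k\big)
 =\epsilon\;\sP\,\pi_0(y)\big(k'\boxtimes\Lambda(x)\big)\,.
\end{equation}
To prove this, we apply $\sS_{12}$ to both sides. The second formulas in
(\ref{Fusion}) and (\ref{lr}) give
\[
 \Lambda(y)\boxtimes k
 =\rho\big(s_{02}(\tilde m_0\tilde n_2)\big)\,\Lambda_\Psi(y\otimes g)\,.
\]
By (\ref{Wact}) and Lemma~\ref{W}, the left side of (\ref{Move}) becomes
\begin{eqnarray*}
 \big(\sF x\rho_1(\tilde m)\sF\otimes J\tilde n^*J\big)\,
   \Lambda_\Psi\big(\hat s(y\otimes g)\big)
 &=&\epsilon\;\hat s(y\otimes g)\,
    \big(\sF\Lambda(x\rho_1(\tilde m))\otimes n\ph\big)\\
 &=&\epsilon\;\hat s(y\otimes g)\,
    \big(\lambda_1(m')\,\sF\Lambda(x)\otimes n\ph\big)\,.
\end{eqnarray*}
The first equality combines (\ref{Lambda}) with the standard relation
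$J_\Psi bJ_\Psi\Lambda_\Psi(a)=aJ_\Psi\Lambda_\Psi(b)$ for
$a,b\in\mathfrak n_\Psi$. For the second, recall that $\Lambda(xa)$ is obtained
from $\Lambda(x)$ by the right action of $\sigma^{\hat\psi}_{i/2}(a)$. For
$a=\rho_1(\tilde m)$ this element is $\rho_1(\beta_{-i/2}\tilde m)=\rho_1(m')$,
and it acts from the right as $\lambda_0(m')$.

On the other hand, the first formulas in (\ref{Fusion}) and (\ref{lr}) give
\[
 \sP\big(k'\boxtimes\Lambda(x)\big)
 =g_2\,\sS_{12}\big(\lambda_1(m')\,\sF\Lambda(x)\otimes n\ph\big)\,.
\]
By (\ref{Pi0}) we have
$\sS_{12}\sP\pi_0(y)\sP^*g_2\sS_{12}=\hat s(y\otimes g)$. This proves
(\ref{Move}).

By (\ref{Ut}), $k'=e^{-i\kappa/4}U_{i/2}\,k$, where $U_{i/2}$ is the positive
self-adjoint operator obtained by continuing $U_t$. The span of the
$k(g,m,n)$ is dense, $U_t$-invariant and contained in the domain of $U_{i/2}$.
Hence it is a core. As $\Lambda(y)$ and $\Lambda(x)$ are bounded, the two sides
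of (\ref{Move}) are continuous in $k$ and $k'$ respectively. So (\ref{Move})
holds, with $k'=e^{-i\kappa/4}U_{i/2}k$, on the whole domain of $U_{i/2}$. Take
$k=\Lambda(z)$. Then $U_{i/2}k=\Lambda(zV_{-i/2})$ by (\ref{Lambda}).
\end{beweis}

\begin{teo}\label{Abstract}
For every invertible flip system $\mu=\epsilon\,e^{-i\kappa/2}$, and therefore
$\kappa\in\frac{2\pi}{3}\Z$.
\end{teo}
\begin{beweis}
Three applications of Proposition~\ref{Rotate} give
\[
 \mu\,Y(x,y,z)=\epsilon\,e^{-3i\kappa/4}\;Y(xV_{-i/2},\,yV_{-i/2},\,zV_{-i/2})\,.
\]
By Lemma~\ref{W}, $\pi_0(V_t)=U_t$. So (\ref{Lambda}) and (\ref{Scale}) give
\[
 Y(xV_{-t},yV_{-t},zV_{-t})=e^{\kappa t/2}\,Y(x,y,z)\,,\qquad t\in\R\,.
\]
Both sides are entire in $t$ by Lemma~\ref{Regular}. Putting $t=i/2$, we obtain
$\mu Y=\epsilon e^{-i\kappa/2}Y$.

It remains to see that $Y\neq0$. Since $\cE$ is a factor, $\pi_0(x)\ne0$ for
$x\ne0$. By separate continuity, the closed span of the vectors
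$\Lambda(y)\boxtimes\Lambda(z)$ contains $k\boxtimes\eta$ for all $k=k(g,m,n)$
and all $\eta\in\cK$. These are total in $H^{\otimes3}$ by (\ref{lr}). This
proves the first claim, and Proposition~\ref{Torsion} gives $e^{3i\kappa}=1$.
\end{beweis}

\begin{teo}\label{Eight}
If $\cM$ is an ungraded net with an ungraded inverse, then $c(\cM)\in8\Z$.
\end{teo}
\begin{beweis}
We may assume that both nets are ample. Choose split weights for them, and
right halves $s,\check s$ of the flips with transition in a small arc $T$ around
$\frac12$. Take a cut of $\cM\otimes\check\cM$ in $T$. By
Lemma~\ref{Local}~(i), $s$ commutes with $\alpha_r\otimes\alpha_t$ and
$\Sigma s$ commutes with $\beta_r\otimes\beta_t$. This is (a). The automorphisms
$s^2$, $\Sigma s\Sigma s^{-1}$ and $(s\otimes\check s)\Sigma_R$ are supported in
$T$. So (b) and (d) follow from Lemma~\ref{Local}~(iv) and (i). Condition (c)
follows from Lemma~\ref{Cut}. Theorem~\ref{Abstract} gives
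$c=12\kappa/\pi\in8\Z$.
\end{beweis}

This proves Theorem~\ref{Main}~(i).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quantization. The fermionic case}\label{Fermi}

Let $\cM$ and $\check\cM$ now be ample graded nets with trivial product. We
will extract a flip system from $\cM^{16}$.

Choose interior arcs $T_-,T,T_+$ with disjoint closures, ordered from left to
right, inside $(\frac13,\frac23)$. For $\cM^2$, Proposition~\ref{Halves} gives a
right half $s$ of the flip with transition in $T$, and a right half $\gamma_R$
of $\gamma$ with transition in $T_+$. Composing $\gamma$ with a right half with
transition in $T_-$, we get an automorphism $\gamma_L$ which equals $\gamma$ to
the left of $T_-$ and is trivial to the right of it. Make the same choices for
$\check\cM^2$, and take a cut of $(\cM\gt\check\cM)^2$ in $T$. We keep the
notation for tensor powers of these data. By Lemma~\ref{Graded}~(ii), the
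graded inner automorphisms which Lemma~\ref{Local}~(iv) produces from them are
inner on the $4$th and $16$th powers.

\begin{lem}\label{Parity}
On $\cM^{16}$ we can perturb $\gamma_L,\gamma_R$ by inner automorphisms
supported in $T_-,T_+$ such that they are commuting involutions and
$\gamma=\Ad z\circ\gamma_L\gamma_R$, with an even unitary $z$ fixed by both.
\end{lem}
\begin{beweis}
The automorphisms $\gamma,\gamma_L,\gamma_R$ commute. On $\cM^4$ there are even
unitaries with
\[
 \gamma=\Ad z\circ\gamma_L\gamma_R\,,\qquad\gamma_L^2=\Ad u_L\,,\qquad
 \gamma_R^2=\Ad u_R\,.
\]
Thus $\gamma_L(z)=\zeta z$ and $\gamma_L(u_L)=\eta u_L$ with scalars
$\zeta,\eta$. As $\gamma_L^2(u_L)=u_L$, we have $\eta^2=1$. Moreover
$\gamma_L(u_R)=u_R$ by Lemma~\ref{Local}~(i). Since $\gamma^2=\id$, the product
$z^2u_Lu_R$ is a scalar. Hence $\zeta^2\eta=1$ and $\zeta^4=1$. The same
argument applies to $\gamma_R$. So on $\cM^{16}$ the unitaries $z,u_L,u_R$ are
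fixed by $\gamma_L$ and $\gamma_R$, and in particular they commute. Replace
$\gamma_L$, $\gamma_R$, $z$ by $\Ad u_L^{-1/2}\circ\gamma_L$,
$\Ad u_R^{-1/2}\circ\gamma_R$, $z\,u_L^{1/2}u_R^{1/2}$.
\end{beweis}

\begin{teo}\label{Half}
For every invertible net, $c(\cM)\in\frac12\Z$.
\end{teo}
\begin{beweis}
Let $M:=\cM^{16}(I)$, with a split weight $\psi$, and define $\check M$
likewise. As in Theorem~\ref{Eight}, conditions (a)--(d) hold with graded tensor
products and graded flips. We remove the grading in three steps.

{\em Step 1: a factor with inner grading.} Let $\mathcal R$ be the weak closure
of the infinite CAR-Algebra in its trace representation. Its even part has
trivial relative commutant. Replace $M$ by $\mathcal R\gt M\gt\mathcal R$, using
the traces to extend $\psi$. Let $\gamma_L$ act as the grading on the left copy
of $\mathcal R$ only, and $\gamma_R$ on the right copy only. Let $s$ exchange the
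right copies. Do the same for $\check M$, and add the left and right copies to
$N_L$ and $N_R$ respectively. All relations above persist.

Let $M^\flat$ be the fixed point algebra of $\gamma_L$ and $\gamma_R$. Its
grading is $\Ad z$ with $z\in M^\flat$. A central element $x$ of $M^\flat$
commutes with $z$, so it is even. It commutes with the even parts of both copies
of $\mathcal R$, so it lies in the original $M$. Every joint eigenvector of
$\gamma_L,\gamma_R$ in $M$ is moved into $M^\flat$ by multiplication with odd
unitaries from the copies of $\mathcal R$. Hence $x$ commutes with $M$, and
$M^\flat$ is a factor. We normalize $z^2=1$.

{\em Step 2: restriction of the data.} By Lemma~\ref{Local}~(i), $\alpha$
commutes with $\gamma_R$ and $\gamma\gamma_L$, and $\beta$ commutes with
$\gamma_L$ and $\gamma\gamma_R$. So both flows restrict to $M^\flat$. The
involutions preserve $\psi$, which therefore restricts to a weight on $M^\flat$
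with modular group $\alpha\beta$ and the same $\kappa$. By the same lemma, $s$
commutes with $\gamma_L$ on either copy and $\Sigma s$ commutes with $\gamma_R$
on either copy. So $s$ restricts to $M^\flat\gt M^\flat$. The unitaries in (b)
and (d) are localized near $T$, and thus lie in the fixed point algebras.

The automorphisms $\gamma_L,\check\gamma_L$ act on $N_L$ only, and
$\gamma_R,\check\gamma_R$ on $N_R$ only. Taking fixed points gives
\[
 M^\flat\gt\check M^\flat=N_L^\flat\gt N_R^\flat\,.
\]
By Lemma~\ref{Local}~(iv), the grading of $N_L$ is
$\Ad z_L\circ(\gamma_L\gt\check\gamma_L)$ with an even unitary $z_L\in N_L$.
Define $z_R$ similarly. Then $z_Lz_R$ is a scalar multiple of $z\gt\check z$.
Since $\gamma_L$ and $\check\gamma_L$ fix $z,\check z$ and $z_R$, we get
$z_L\in N_L^\flat$, and likewise $z_R\in N_R^\flat$. So all four algebras have
inner gradings.

{\em Step 3: Klein transformation.} If $Q_1,Q_2$ are graded by even self-adjoint
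unitaries $z_i\in Q_i$, then $x\otimes y\mapsto xz_1^{|y|}\gt y$ is an
isomorphism $Q_1\otimes Q_2\to Q_1\gt Q_2$. Hence $M^\flat\gt\check M^\flat$ is
a factor. So are $N_L^\flat$ and $N_R^\flat$, whose centres are even. For
factors these isomorphisms are associative and intertwine products of flows,
because a flow fixes $z_i$. They intertwine products of automorphisms up to
conjugation by $z_2$. They intertwine the two flips up to conjugation by
$\frac12(1+z_1+z_2-z_1z_2)$, which is fixed by the flows. So (a)--(d) hold for
$M^\flat$ with ordinary tensor products.

Theorem~\ref{Abstract} now gives $16\,c(\cM)=12\kappa/\pi\in8\Z$.
\end{beweis}

This proves Theorem~\ref{Main}~(ii).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Relation to the Chern number}\label{Chern}

It remains to evaluate $c$ on Fock states. Let $P$ be a basis projection on
$(\mathfrak h,\Gamma)$, and let $X\mapsto Q_X$ be a spectral measure on $S^1$
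commuting with $\Gamma$. The algebras generated by the $a(q)$,
$q\in Q_X\mathfrak h$, in the Fock representation form a net $\cM_P$. Direct
sums correspond to graded tensor products \cite[Section~2]{BJL}. We write
$\equiv$ for equality modulo Hilbert--Schmidt operators and assume that
\begin{equation}\label{HS}
 Q_XPQ_Y\equiv0\qquad\mbox{whenever}\quad\overline X\cap\overline Y=\emptyset\,.
\end{equation}
On $\Z^2$ this holds if $\|P(x,y)\|_2=O(|x-y|^{-r})$ for some $r>2$.
Approximating by step functions, one sees that $P$ commutes with every
continuous function of the spectral measure up to a compact operator. So
\begin{equation}\label{Index}
 \nu(P):=\ind\big(PUP|_{P\mathfrak h}\big)\,,\qquad U:=\int_{S^1}\zeta\,dQ(\zeta)\,,
\end{equation}
is defined. Up to the choice of orientation, this is the index form of the
Chern number \cite{ASS}.

\begin{pro}\label{Decouple}
If $\nu(P)=0$, then $\cM_P^2$ is trivial.
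\end{pro}
\begin{beweis}
Divide the circle into consecutive short arcs $I_1,K_1,\ldots,I_{2n},K_{2n}$.
Let $X$ be the union, over even $j$, of the arcs from the midpoint of $I_j$ to
that of $I_{j+1}$. The operator $B_0:=PQ_XP+P^\perp Q_XP^\perp$ commutes with
$P$, and $Q_X-B_0=[P,[P,Q_X]]$. Put $B_j:=Q_{I_j}B_0Q_{I_j}$. By (\ref{HS}),
\[
 B:=\sum_jB_j+\sum_{j\ {\rm even}}Q_{K_j}\;\equiv\;B_0\,.
\]
So $[e^{2\pi iB},P]\equiv0$. Using (\ref{HS}) again, we get $[u_j,P]\equiv0$ for
$u_j:=e^{2\pi iB_j}$. Deform $B$ linearly into a continuous real function which
agrees with $Q_X$ on the $K_j$. This shows that
$\ind(Pu_jP)=\pm\nu(P)=0$, and hence also $\ind(P^\perp u_jP^\perp)=0$. So
there is a unitary $v_j\equiv u_j$ commuting with $P$.

Define $\tau(e^{2\pi it}):=t$ for $0\le t<1$, and $h:=1_{\{\tau>1/2\}}-\tau$.
The function $h(\zeta)/(\zeta-1)$ is bounded, so
$h(v_j)(1-Q_{I_j})\equiv0$. The functions $(\zeta-1)\tau$ and $\tau^2-\tau$ are
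Lipschitz, and $f(u_j)\equiv f(v_j)$ for Lipschitz $f$ \cite{Kitt}. Since
$0\le B_j\le1$, it follows that
\[
 B_jh(v_j)\equiv(\tau h)(v_j)\,,\qquad B_j^2-B_j\equiv(\tau^2-\tau)(v_j)\,.
\]
As $\tau+h$ is idempotent, $B_j+h(v_j)$ is idempotent modulo Hilbert--Schmidt
operators. So $B_j+h(v_j)\equiv q_j$ for a projection $q_j\le Q_{I_j}$. The
projection $q:=\sum q_j+\sum_{j\ {\rm even}}Q_{K_j}$ satisfies $[q,P]\equiv0$.

Let $E_j$ be the product of $Q_{I_j\cup K_j\cup I_{j+1}}$ with $q$ for even $j$,
and with $1-q$ for odd $j$. These projections sum to $1$, and $E_iPE_j\equiv0$
for $i\ne j$. So $P\equiv\sum P_j$ with projections $P_j\le E_j$. Now
$\cM_P^2$ is the net of the gauge invariant quasi-free state given by $P$ on the
CAR-Algebra over the complex space $\mathfrak h$. By the Shale--Stinespring
criterion \cite{Araki}, its representation is equivalent to that of $\sum P_j$.
The algebras of the spaces $E_j\mathfrak h$ therefore form a factorization.
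\end{beweis}

The chiral Majorana field has $\mathfrak h=L^2(\R)$ with complex conjugation.
Its basis projection $P_+$ projects onto the Hardy space of the lower
half-plane. We identify $\R\cup\{\infty\}$ with $S^1$ by an orientation
preserving M\"obius map which takes $[0,\infty)$ to $I$. Then (\ref{HS}) holds
and $\nu(P_+)=1$. Likewise $P_-:=1-P_+$ has $\nu(P_-)=-1$.

\begin{pro}\label{Majorana}
The net $\cM_{P_+}$ has a split weight with $\kappa=\pi/24$.
\end{pro}
\begin{beweis}
The computation is carried out in the appendix.
\end{beweis}

\begin{teo}
If $P$ satisfies (\ref{HS}), then $\cM_P$ is invertible and $c(\cM_P)=\nu(P)/2$.
\end{teo}
\begin{beweis}
Add $|\nu(P)|$ copies of $P_+$ or $P_-$ to $P$ so that the index vanishes.
Proposition~\ref{Decouple} shows that $\cM_P$ is invertible. Applied to
$P_+\oplus P_-$, it gives $c(\cM_{P_-})=-c(\cM_{P_+})$. By additivity,
$c(\cM_P)=\nu(P)\,c(\cM_{P_+})$, and $c(\cM_{P_+})=\frac12$ by
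Proposition~\ref{Majorana}.
\end{beweis}

This completes the proof of Theorem~\ref{Main}.

\begin{rem}
Every value in $\frac12\Z$ is attained by a Fock state on the lattice. Applied
to $\cM_{P_+}$, Section~\ref{Fermi} gives a flip system with $\kappa=2\pi/3$, so
Theorem~\ref{Abstract} is also sharp. We have not constructed a state with
$c=8$ of a spin system with finite-dimensional sites. Nor do we address whether
$c=0$ forces a phase to be trivial, or whether $c$ gives the thermal Hall
conductance of an interacting parent Hamiltonian.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Appendix}

We prove Proposition~\ref{Majorana}, using the following known properties of
the chiral Majorana field \cite{Wass,CKL,FeH}. For a real vector field
$g\,\partial_x$ which is smooth on $\R\cup\{\infty\}$, the stress tensor $T(g)$
is linear in $g$ and essentially self-adjoint on a common core containing the
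vacuum $\Omega$. The unitaries $e^{itT(g)}$ are even and implement the flow of
$g$. If $g_r$ is the push-forward of $g$ under the flow of $f$ at time $r$, then
\begin{equation}\label{Vir}
 e^{itT(f)}\,T(g)\,e^{-itT(f)}
 =T(g_t)-\frac1{48\pi}\int_0^t\!\!\int f'''g_r\,dx\,dr\,.
\end{equation}
We have $T(x)\Omega=0$. For $g$ linear near infinity, $\|T(g)\Omega\|^2$ is a
constant multiple of the Dirichlet integral of the harmonic extension of $g'$
to the upper half-plane. The vacuum state $\omega$ is faithful on
$M=\cM_{P_+}(I)$, with modular group $\Ad e^{-2\pi itT(x)}$.

\medskip
\begin{beweis}
Let $f$ equal $x$ outside a compact subset of $(0,\infty)$ and vanish on the
middle third of $I$. By twisted duality \cite[Section~7]{BJL}, the cocycle
$u_t:=e^{-2\pi itT(f)}e^{2\pi itT(x)}$ lies, for each $t$, in the algebra of an
interior arc. It defines a weight $\psi$ with
$\sigma^\psi_t=\Ad e^{-2\pi itT(f)}$. This weight is split. If $f_L$ is the part
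of $f$ between $0$ and the middle third, then $\alpha_r$ is induced by the flow
of $f_L$ at time $-2\pi r$.

We approximate $\alpha_r$ by inner automorphisms. Fix $r,t$ and a smooth $\chi$
which is $0$ on $(-\infty,-2]$ and $1$ on $[-1,\infty)$. For large $n$ put
\[
 \chi_n(x):=\chi(n^{-1}\log|x|)\,,\quad k_n:=x\chi_n\,,\quad
 f_n:=f_L\chi_n\,,\quad v_n:=e^{-2\pi irT(f_n)}\in M\,.
\]
The push-forward of $f_n$ under the flow of $f$ at time $-2\pi t$ is $f_n+d_n$,
where $d_n(x)=x\big(\chi_n(e^{2\pi t}x)-\chi_n(x)\big)$ for $x>0$ and $d_n=0$
otherwise. Extend $k_n'$ radially to the upper half-plane, and extend $d_n'$ as
$d_n'(|\zeta|)(1-\arg\zeta/\pi)$. In the coordinate $\log\zeta$ one sees that
both Dirichlet integrals are $O(1/n)$. Hence
\begin{equation}\label{Small}
 \|T(k_n)\Omega\|\to0\,,\qquad\|T(d_n)\Omega\|\to0\,.
\end{equation}

Comparing the underlying diffeomorphisms of $(0,\infty)$, we find for large $n$
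\[
 \Ad v_n^*\circ\alpha_r=\Ad\big(e^{2\pi irT(k_n)}e^{-2\pi irT(x)}\big)
 \quad\mbox{on }M\,.
\]
By (\ref{Small}), $\omega_n:=\omega\circ\Ad v_n^*$ converges in norm to
$\omega\circ\alpha_{-r}$. So the Connes cocycles converge strongly
\cite[Section~IX.1]{Tak}. Also $v_nu_tv_n^*=\alpha_r(u_t)$ for large $n$.
Therefore
\begin{equation}\label{Limit}
 v_n\sigma_t^\psi(v_n^*)=\alpha_r(u_t)\,(D\omega_n:D\omega)_t\,u_t^*
 \;\longrightarrow\;(D(\psi\circ\alpha_{-r}):D\psi)_t=e^{i\kappa rt}\,.
\end{equation}

On the other hand, $\int_0^\infty f'''f_L\,dx=\frac12f'(0)^2=\frac12$. So
(\ref{Vir}) shows that $\sigma^\psi_t$ maps $T(f_n)$ to $T(f_n+d_n)+t/24$, and
\[
 v_n\sigma_t^\psi(v_n^*)
 =e^{i\pi rt/12}\;e^{-2\pi irT(f_n)}\,e^{2\pi irT(f_n+d_n)}
 \quad\mbox{if the central charge is }1\,.
\]
With the coefficient $1/48\pi$ of (\ref{Vir}), which belongs to central charge
$\frac12$, the constant $t/24$ is $\frac{2\pi t}{48\pi}\cdot\frac12=t/48$ and
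the prefactor is $e^{i\pi rt/24}$.

By the Trotter formula, the product of the last two unitaries is a strong limit
of products of operators $e^{-iqT(f_n)}e^{iq'T(d_n)}e^{iqT(f_n)}$ with
$|q|\le2\pi|r|$. By (\ref{Vir}), these depend only on the values of $f_n$ near
the corresponding orbit of the support of $d_n$. There $f_n=k_n$ for large $n$.
So we may replace $f_n$ by $k_n$, and then the vacuum expectation of the product
tends to $1$ by (\ref{Small}). Comparison with (\ref{Limit}) gives
$e^{i\kappa rt}=e^{i\pi rt/24}$ for all $r,t$, that is, $\kappa=\pi/24$.
\end{beweis}

\end{document}
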